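\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conj}[theorem]{Conjecture}

\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sco}{\operatorname{sc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Strongly connected clusters of randomly oriented planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 05A16, 05C20, 82B43}

\begin{document}
\maketitle

\begin{abstract}
We study diode percolation on critical Boltzmann planar maps: each edge can be crossed in one direction, in both, or in neither, and each direction is available with probability $1/2$. The vertices that can be reached from a given one form an ordinary critical percolation cluster. Strongly connected clusters are smaller, and simulations on planar lattices indicate that they have a critical exponent of their own.

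We compute this exponent on random maps. In a map of the $\ell$-gon, the strongly connected cluster of the boundary has expected volume asymptotic to $C\ell^{5/2-s_*}$, where $s_*=\frac3\pi\arccos\frac\gamma2=0.91623\ldots$ and $\gamma$ is the real root of $\gamma^3+2\gamma^2-\gamma-3$. The exponent is transcendental, and it is the same for every positive density of one-way edges. The KPZ relation then suggests the fractal dimension $1.8035\ldots$ on Euclidean lattices.
\end{abstract}

\section{Introduction}

Percolation with randomly oriented edges goes back to Broadbent and Hammersley \cite{BH}, and has since been studied under the names of diode percolation \cite{Red} and randomly oriented lattices \cite{Gri}. When the two directions of an edge are equally likely to be available, one-way connections bring nothing new. Indeed, as observed by McDiarmid \cite{McD}, the set of vertices that can be reached from a given vertex is distributed as a bond percolation cluster. This correspondence says nothing about \emph{strongly connected} clusters, in which any two vertices can be reached from each other. De Noronha et al.\ \cite{dN} found numerically that at criticality, on planar lattices, these clusters have a fractal dimension close to $1.80$, whereas percolation clusters have dimension $91/48\approx1.896$. To our knowledge, no exact value has been proved or conjectured for this exponent in any two-dimensional model. The nearest known results concern another notion of double connectivity: the backbone exponent was found by Nolin, Qian, Sun and Zhuang \cite{NQSZ}, and its three-arm analogue by Cai \cite{Cai}. The present paper determines the exponent of strongly connected clusters on random planar maps.

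Our starting point is the approach of Bernardi, Curien and Miermont \cite{BCM} to percolation on triangulations. They cut the map along a cluster, and find that the cluster is a Boltzmann map whose face weights count the ``islands'' lying in its faces. A strongly connected cluster can be cut out in the same way. It is again weighted by a product over its faces, but there is an extra factor, the number of its strongly connected orientations. We will see that this factor can be handled exactly, and that the unknown island weights are determined by those of ordinary percolation.

\paragraph*{Boltzmann maps and diode percolation.}
A \emph{map of the $\ell$-gon} is a rooted planar map whose root face is bounded by a simple cycle of length $\ell$. Loops and multiple edges are allowed. Let $M_\ell$ be a critical Boltzmann map of the $\ell$-gon, meaning that the probability of a map with $e$ edges is proportional to $12^{-e}$. Fix $a\in(0,1]$. Boundary edges can be crossed both ways, and the other edges are independently
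\begin{itemize}
\item \emph{one-way}, with probability $a/2$ for each of the two directions,
\item \emph{two-way}, with probability $(1-a)/2$,
\item \emph{blocked}, with probability $(1-a)/2$.
\end{itemize}
Each direction is thus available with probability $1/2$, which is the bond percolation threshold of large uniform planar maps \cite{MN}. For $a=1$ we simply orient the inner edges uniformly at random.

Let $\fS_\ell$ be the strongly connected cluster of the boundary. Its \emph{volume} $\vol(\fS_\ell)$ is the sum of the degrees in $M_\ell$ of its vertices. Let $\gamma=1.147899\ldots$ be the only real root of $\gamma^3+2\gamma^2-\gamma-3$, and put
\[
s_*=\frac3\pi\arccos\frac\gamma2=0.91623\ldots
\]

\begin{theorem}[Main result]\label{thm:main}
For every $a\in(0,1]$ there is a constant $C(a)\in(0,\infty)$ such that
\[
\mathbb{E}\big[\vol(\fS_\ell)\big]\underset{\ell\to\infty}{\sim}C(a)\,\ell^{\,5/2-s_*}.
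\]
\end{theorem}

The exponent $5/2-s_*=1.5837\ldots$ should be compared with $2$ for the whole map, and with the value $7/4$ predicted in \cite{BCM} for a percolation cluster. The fact that it does not depend on $a$ is an instance of the universality proposed in \cite{dN}.

The number $s_*$ is transcendental. Indeed $e^{i\pi s_*/3}$ is algebraic, so by the Gelfond--Schneider theorem $s_*$ is either rational or transcendental. If it were rational, all the conjugates of $\gamma$ would be real, whereas our cubic is irreducible with discriminant $-31$.

Theorem \ref{thm:main} is a statement about random maps. Its counterpart for Euclidean lattices is formulated in Section \ref{sec:kpz} as a conjecture, which we do not prove.

\paragraph*{A word on the proofs.}
Section \ref{sec:islands} sets up the island decomposition. In Section \ref{sec:gf} we apply deletion--contraction along the boundary of the cluster. This shows that a series built from the island weights is the functional inverse of an explicit algebraic function coming from percolation. Strongly connected orientations are counted by the Tutte polynomial at $(0,2)$ \cite{LV}, which formally is a Potts model with $-1$ colours, and the idea of such an inversion comes from the Potts matrix model \cite{Daul,ZJ}. We prove directly what we need.

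Differentiating the inversion formula gives a linear equation for clusters with a marked face. A linearization of this kind underlies M\'enard's work on percolation in the UIPT \cite{Men}. The equation is first obtained for small weights, and Section \ref{sec:critical} carries it to the critical point. In Section \ref{sec:exponent} we turn it into a relation for a Dirichlet series with non-negative coefficients, whose first pole is $s_*$.

\section{Networks and island decomposition}\label{sec:islands}

Throughout, $a$ is fixed, and $C$ denotes positive constants that may change from line to line. For a Laurent series, $[\,\cdot\,]_-$ and $[\,\cdot\,]_+$ are the parts with negative and with non-negative exponents.

\subsection{Networks}
Maps are planar and rooted at a corner of the root face. The other faces are called \emph{inner}. The map with one vertex and no edge is allowed.

Fix an integer $j\ge1$. We consider maps in which each side of each edge is declared \emph{wired} or \emph{free}. The sides along an inner face are all of the same kind, and wired inner faces have degree $j$. An edge with a wired side is two-way and has weight $1$. Any other edge is one-way (weight $a$ for each direction), two-way (weight $1-a$) or blocked (weight $1-a$). A map with these data is a \emph{network}. Its weight is the product of its edge weights and of
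\[
t\ \text{ per vertex},\qquad t\,2^{-k}\ \text{ per free inner face of degree }k,\qquad jr\ \text{ per wired inner face}.
\]
Suppose that there are $e$ edges, no wired inner face, and that the root face has degree $n$. By Euler's formula, the vertices and faces then contribute
\begin{equation}\label{eq:euler}
t\,2^n(t/4)^e .
\end{equation}
The four edge weights add up to $2$, so the model of Theorem \ref{thm:main} corresponds to $t=t_c:=1/6$.

The \emph{cluster} $\fS$ of a network consists of the vertices strongly connected to the root vertex, together with the non-blocked edges between them. The network is \emph{coherent} if every edge incident to the root face or to a wired face belongs to $\fS$. Let $H_{n,b}$ be the total weight of the coherent networks whose root face, read from the root corner, has $n$ wired sides followed by $b$ free sides. We put $w_n=H_{n,0}$, $G_b=H_{0,b}$, and
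\[
w(x)=\sum_{n\ge0}w_nx^{-n-1},\qquad G(m)=\sum_{b\ge0}G_bm^{-b-1}.
\]
There are at most $12^e$ maps with $e$ edges, and here $e\ge(n+b)/2$. Hence
\begin{equation}\label{eq:small}
|H_{n,b}|\le Ct\,(C\sqrt t)^{n+b}\qquad\text{for small $t$ and }|jr|\le t2^{-j}.
\end{equation}

Unless stated otherwise $r=0$, and a dot denotes $\partial_r$ at $r=0$. Thus $\dot G_b$ and $\dot w_n$ count coherent networks with exactly one wired inner face, in which a corner is marked. All these quantities are power series in $t$ with non-negative coefficients, and $\dot G_0=\dot w_0=0$.

\subsection{Wired boundaries and bond percolation}
A network whose root face is wired is always coherent when $r=0$. So $w_n$ does not depend on $a$. It is also the weight of bond percolation configurations, each edge being open or closed with weight $1$, in which all boundary edges are open. We set
\[
f(x)=w(2-x).
\]
The next lemma is the self-dual gasket decomposition of \cite{BBG}; see also \cite{BDS}.

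\begin{lemma}\label{lem:perc}
For small $t$, on the unit circle, $\big[w^2-(x-f)w\big]_-=0$.
\end{lemma}

\begin{proof}
Cut a percolated map along the open cluster of its boundary. A face of degree $k$ of this cluster contains a map of the $k$-gon in which all inner edges touching the boundary are closed. If this map has $e$ inner edges, its inner vertices and faces contribute $t2^{-k}(t/4)^e$.

Contract the $k$-gon to a vertex, of degree $l$ say, and take the dual map, exchanging open and closed edges. We obtain a configuration counted by $w_l$. This operation is $\binom{k+l-1}{l}$-to-one, because it forgets how the $l$ half-edges were spread over the $k$ boundary vertices. By \eqref{eq:euler}, the total weight of the fillings is $f_k=\sum_l\binom{k+l-1}{l}2^{-k-l}w_l$, so that $\sum_kf_kx^{k-1}=f(x)$.

The cluster is therefore a Boltzmann map with weight $t$ per vertex and $f_k$ per inner face of degree $k$. Removing its root edge gives Tutte's equation $w_{n+1}=\sum_iw_iw_{n-1-i}+\sum_kf_kw_{n+k-1}$, which is the claim.
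\end{proof}

\subsection{Cutting along the strongly connected cluster}

\begin{definition}
An \emph{island} of perimeter $k$ is a map of the $k$-gon, with free inner faces and with states on its inner edges, in which no directed walk of positive length along inner edges both starts and ends on the boundary.
\end{definition}

The weight of an island is that of its inner vertices, edges and faces. Let $q_k$ be the total weight of the islands of perimeter $k$, and $Q(m)=\sum_{k\ge1}q_km^{k-1}$. The contraction used above gives $q_k\le Ct\,2^{-k}(1-\sqrt{6t})^{-k}$ for small $t$, so $Q=O(t)$ on $|m|\le7/4$.

Given a map $\fs$ with wired and free sides, let $\sco(\fs)$ be the total weight of the choices of edge states, with no blocked edge, that make $\fs$ strongly connected.

\begin{lemma}\label{lem:island}
For small $t$ and $r$,
\[
H_{n,b}=\sum_{\fs}\sco(\fs)\;t^{\#\mathrm{vertices}}\,(jr)^{\#\mathrm{wired\ inner\ faces}}\prod_{F\ \mathrm{free\ inner\ face}}q_{\deg F},
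\]
where $\fs$ ranges over the maps whose root face has $n$ wired sides followed by $b$ free sides.
\end{lemma}

\begin{proof}
Cut a coherent network along the edges of $\fS$. The root face and the wired faces are faces of $\fS$. Any other face of $\fS$ contains an island, since a directed walk from $\fS$ to $\fS$ lies in $\fS$. Conversely, gluing islands into the free inner faces of a strongly connected map $\fs$ produces a coherent network with cluster $\fs$.
\end{proof}

\section{Weight of clusters via generating functions}\label{sec:gf}

\subsection{The wired disk function}
Put $y=x-1$ and $\zeta=\frac13\sqrt{1-6t}$.

\begin{lemma}\label{lem:cubic}
For $0<t\le t_c$ the series $w(x)$ converges on $|x|\ge1$, and $w(1)=\frac13-\zeta$. The functions
\[
Z_1=w-x+\tfrac23,\qquad Z_2=f+x-\tfrac43,\qquad Z_3=\tfrac23-w-f
\]
are the three roots of
\begin{equation}\label{eq:cubic}
y^2\big(Z-\tfrac23\big)=(Z+\zeta)^2(Z-2\zeta).
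\end{equation}
\end{lemma}

\begin{proof}
Let $t$ be small. We have $Z_1+Z_2+Z_3=0$. The function $Z_2$ is analytic in the unit disc, and so is $Z_1Z_3$ by Lemma \ref{lem:perc}. The same then holds for the elementary symmetric functions $e_2,e_3$ of the $Z_i$. The substitution $x\mapsto2-x$ exchanges $Z_1$ and $Z_2$, so $e_2$ and $e_3$ are entire and even in $y$.

Since $w\sim t/y$ at infinity, $e_2=-y^2-\frac13+2t$ and $e_3=-\frac23y^2+e_3|_{y=0}$. At $y=0$ we have $Z_1=Z_2=w(1)-\frac13$, and the value of $e_2$ shows that this number is $-\zeta$. Hence $e_3|_{y=0}=2\zeta^3$, which gives \eqref{eq:cubic}.

The series $w(1)$ has non-negative coefficients in $t$ and equals $\frac13-\zeta$, so it converges up to $t_c$. The identities extend to $t\le t_c$ as identities between power series in $t$.
\end{proof}

The discriminant of \eqref{eq:cubic} vanishes when $y=0$ and when
\[
y^2=\tfrac32\Big(1-3\zeta^2\pm\sqrt{(1-3\zeta)(1+\zeta)^3}\Big).
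\]
The product of these two values of $y^2$ is $9\zeta^3(3\zeta+2)$. Let $c_-<c_+\le1$ be the corresponding values of $x$ with $y\le0$. They are analytic in $t\in(0,t_c)$, where $c_+<1$, and they tend to $1-\sqrt3$ and $1$ as $t\uparrow t_c$. For $x\notin[c_-,c_+]$ we define $z=z(x)$ by $|z|>1$ and
\[
x=\frac{c_++c_-}2+\frac{c_+-c_-}4\Big(z+\frac1z\Big),\qquad\text{so that}\qquad\frac{dz}z=\frac{dx}{\sqrt{(x-c_+)(x-c_-)}}.
\]

For small $t$, Lemma \ref{lem:perc} reads $w^2-(x-f)w+\Pi=0$, where $\Pi=t+O(t^2)$ is analytic in the closed unit disc. By Rouch\'e's theorem, $(x-f)^2-4\Pi$ has exactly two zeros in this disc, close to $\pm2\sqrt t$. They are branch points of $w$, so they are $c_\pm$. Thus
\begin{equation}\label{eq:onecut}
2w-x+f=-M(x)\sqrt{(x-c_+)(x-c_-)},
\end{equation}
where $M$ is analytic and has no zero in the closed unit disc.

On the line $x=1+i\tau$ the functions $f$ and $w$ are complex conjugates. We write $f-w=i\eta(\tau)$, where $\eta$ is real and odd.

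\begin{lemma}\label{lem:eta}
For $\tau>0$ and $t<t_c$ we have $\eta\ge0$ and $|\partial_t\eta|\le C\tau^{-2/3}$, with $C$ independent of $t$.
\end{lemma}

\begin{proof}
The root $Z=Z_3$ is real, and $Z\ge2\zeta$ because $|w|\le w(1)$. Since $Z_2-Z_1=i(\eta+2\tau)$, Lemma \ref{lem:cubic} gives
\[
(\eta+2\tau)^2=4\tau^2+3(Z^2-4\zeta^2).
\]
As $\eta+2\tau$ is positive for large $\tau$, we get $\eta\ge0$ by continuity. Differentiating this equation and \eqref{eq:cubic} in $t$ yields
\[
(\eta+2\tau)\,\partial_t\eta=\frac{6(Z+\zeta)(Z-2\zeta)+4\tau^2}{3(Z^2-\zeta^2)+\tau^2}.
\]
The numerator lies between $0$ and $2(\eta+2\tau)^2$, the denominator is at least $Z^2+\tau^2$, and $\eta+2\tau\le2(Z+\tau)$. So $|\partial_t\eta|\le C/(Z+\tau)$. Finally, \eqref{eq:cubic} implies $\frac23\tau^2\le Z^3+\tau^2Z\le(Z+\tau)^3$.
\end{proof}

At $t=t_c$, Lemma \ref{lem:cubic} shows that $w$ is analytic outside $[1-\sqrt3,1]$. Near $x=1$ it has a convergent expansion in powers of $y^{1/3}$,
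\begin{equation}\label{eq:puiseux}
w(1+y)=\tfrac13-(\tfrac23)^{1/3}y^{2/3}+O(y).
\end{equation}

\subsection{Mixed boundary conditions}
For small $t$ and $r$, the function
\[
K(m)=m-aQ(m)+aG(m)
\]
is $m+O(t)$ on $\frac14\le|m|\le\frac74$. It therefore has an analytic inverse $m(x)$ on $\frac12\le|x|\le\frac32$.

\begin{proposition}\label{prop:inverse}
For small $t$ and $r$ we have $m(x)=x+a\big(F(x)-w(x)\big)$, where $F$ is analytic in the closed unit disc and
\begin{equation}\label{eq:tutte}
\big[w^2-(x-F-jr\,x^{j-1})\,w\big]_-=0 .
\end{equation}
When $r=0$ we have $F=f$, that is,
\begin{equation}\label{eq:m}
m(x)=x+a\big(w(2-x)-w(x)\big).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Two recursions.} Let $e$ be an edge of $\fs$ with two free sides, and let $\fs^e$ be $\fs$ with $e$ forced to be two-way, with weight $1$. If $e$ is not a bridge, then
\[
\sco(\fs)=\sco(\fs^e)+a\,\sco(\fs-e).
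\]
To see this, fix the states of the other edges. If $\fs-e$ is strongly connected, both orientations of $e$ make $\fs$ strongly connected. If $\fs^e$ is strongly connected and $\fs-e$ is not, exactly one does: at least one by the theorem of Boesch and Tindell \cite{BT}, and not both, since $e$ would then be superfluous. If instead $e$ is a bridge between $\fs_1$ and $\fs_2$, it has to be two-way, and
\[
\sco(\fs)=(1-a)\sco(\fs^e)=\sco(\fs^e)-a\,\sco(\fs_1)\sco(\fs_2).
\]
We apply this, in the sum of Lemma \ref{lem:island}, to the edge carrying the first free side of the root face. If the other side of that edge is wired, wiring the first one changes nothing. We obtain, for $b\ge1$,
\begin{equation}\label{eq:free}
H_{n,b}=H_{n+1,b-1}+a\sum_{k\ge1}q_kH_{n,b+k-2}-a\sum_{i=0}^{b-2}G_iH_{n,b-2-i}.
\end{equation}
Next, delete the last edge along a wired root face. Unless this edge is a bridge, its endpoints remain joined by two-way edges, so $\sco$ is unchanged. Therefore
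\begin{equation}\label{eq:wired}
w_{n+1}=\sum_{i=0}^{n-1}w_iw_{n-1-i}+jr\,w_{n+j-1}+\sum_{k\ge1}q_kH_{n,k-1}.
\end{equation}

\emph{Solving the first recursion.} For an absolutely convergent power series $\varphi=\sum_b\varphi_bm^b$, put $L_n(\varphi)=\sum_b\varphi_bH_{n,b}$. Then \eqref{eq:free} says that $L_{n+1}(\varphi)=L_n([K\varphi]_+)$, and we have $aL_0(\varphi)=[m^{-1}]K\varphi$. Let $|x|=5/4$. The absolute values of the coefficients of $K$ add up to $1+O(t)$, so
\[
\sum_{n\ge0}L_n(\varphi)x^{-n-1}=L_0(\psi),
\]
where $\psi$ is the unique absolutely convergent power series with $[(x-K)\psi]_+=\varphi$.

Split $\log(1-K(m)/x)=B_++B_-$ according to the powers of $m$, with $B_-=\sum_{i\ge1}B_im^{-i}$. Then $\psi=x^{-1}e^{-B_+}[e^{-B_-}\varphi]_+$, because this choice gives $(x-K)\psi=\varphi-e^{B_-}[e^{-B_-}\varphi]_-$. It follows that
\begin{equation}\label{eq:WH}
a\sum_{n\ge0}L_n(\varphi)x^{-n-1}=[m^{-1}]\big(e^{-B_-}\varphi\big).
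\end{equation}
An integration by parts and the substitution $x'=K(m)$ show that $iB_i=[m(x)^i]_-$, where the bracket now refers to powers of $x$.

Taking $\varphi=1$ in \eqref{eq:WH} gives $aw=-[m(x)]_-$. This defines $F$. Taking $\varphi=m$ gives
\[
a\sum_nH_{n,1}x^{-n-1}=\tfrac12B_1^2-B_2=a\big[(x+aF)w\big]_- .
\]
By \eqref{eq:free} we have $H_{n,1}=w_{n+1}+aL_n(Q)$. Hence $\sum_nL_n(Q)x^{-n-1}=[Fw]_-$, and \eqref{eq:wired} becomes \eqref{eq:tutte}.

For $r=0$, comparing with Lemma \ref{lem:perc} shows that $(F-f)w$ is analytic in the unit disc. Since $w$ has branch points there, $F=f$.
\end{proof}

From now on $m=m(x)$ denotes the function \eqref{eq:m}, for all $t\le t_c$. It maps the line $\Re x=1$ to itself:
\begin{equation}\label{eq:line}
m(1+i\tau)=1+i\big(\tau+a\eta(\tau)\big),\qquad |m-1|\ge|\tau| .
\end{equation}

\subsection{Marking a face}
Define
\[
\chi_\rho(z)=\frac{\rho}{z-\rho}=\sum_{h\ge1}\rho^hz^{-h},\qquad \pi_h=[z^h]\,x(z)^j,\qquad S_j(\rho)=\sum_{h\ge1}h\,\pi_h\,\rho^h .
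\]
For a function $\Psi$ of $z=z(x)$ we set
\begin{equation}\label{eq:bracket}
\langle\Psi\rangle=\sum_{b\ge1}\frac{\dot G_b}{2\pi i}\int_{\Re x=1}\Psi\,m^{-b-1}\,dm,
\end{equation}
the line being oriented upwards. Note that $\langle1\rangle=0$.

\begin{proposition}\label{prop:linear}
Let $x_1>1$ and $\rho=1/z(x_1)$. For small $t$,
\begin{align}
\big\langle2\chi_\rho(z)+\chi_\rho(1/z)\big\rangle&=S_j(\rho),\label{eq:E1}\\
\sqrt{(x_1-c_+)(x_1-c_-)}\;\dot w(x_1)&=S_j(\rho)-\big\langle\chi_\rho(z)\big\rangle .\label{eq:E2}
\end{align}
\end{proposition}

\begin{proof}
Put $P=\dot F+jx^{j-1}$. Differentiating \eqref{eq:tutte} in $r$ shows that $(2w-x+f)\dot w+Pw$ extends analytically to the unit disc. By \eqref{eq:onecut}, it follows that
\[
\big(\dot w+\tfrac12P\big)\,dx=N(x)\,\frac{dz}z,\qquad\text{with $N$ analytic in the unit disc.}
\]
In particular $\dot w$ is analytic for $|z|>1$. It is $O(x^{-2})$ at infinity, so $\dot w\,dx=dA(z)$ with $A(z)=\sum_{h\ge1}\alpha_hz^{-h}$. Under $z\mapsto1/z$, the form $P\,dx$ is invariant and the form $N\,dz/z$ changes sign. Comparing Laurent coefficients gives $P\,dx=-d\big(A(z)+A(1/z)\big)$.

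The series $Q$ does not depend on $r$. Differentiating $K(m(x))=x$ in $r$ therefore gives
\[
\dot G(m)\,dm=(\dot w-\dot F)\,dx=d\big(2A(z)+A(1/z)+x^j\big).
\]
Call this form $\omega$. On a circle $|z|=\mathrm{const}$ with $1<|z|<1/\rho$, close to the unit circle,
\[
\frac1{2\pi i}\oint z^{-h}\omega=h(\alpha_h+\pi_h),\qquad\frac1{2\pi i}\oint z^{h}\omega=-h(2\alpha_h+\pi_h).
\]
Multiplying by $\rho^h$ and summing over $h$ gives \eqref{eq:E1} and \eqref{eq:E2}, with integrals over this circle. We move the contour to $|x|=1$, and then to the line $\Re x=1$. This is legitimate because on $\{|x|\ge1,\ \Re x\le1\}$ we have $m=x+O(t)$, so the integrands are analytic and $O(|x|^{-2})$.
\end{proof}

\section{On the passage to the critical point}\label{sec:critical}

We write $\beta^{(j)}_b$ for the value of $\dot G_b$ at $t=t_c$.

\subsection{A priori bounds}

\begin{lemma}\label{lem:surgery}
At $t=t_c$,
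\[
\beta_b^{(j)}\le C_j\,\beta_b^{(1)},\qquad\beta_b^{(1)}\le C\,\partial_t(G_b+G_{b-1}),\qquad\beta_b^{(j)}\le C_b\,\partial_tw_j,
\]
where $C_j$ depends only on $j$ and $C_b$ only on $b$. For $j=1$ we also have $\dot w_n\le C\,\partial_t(w_n+w_{n-1})$.
\end{lemma}

\begin{proof}
For the first bound, replace each edge of the wired face by two parallel one-way edges of opposite directions, and declare the face free. Then insert, in its marked corner, a loop bounding a wired face of degree $1$. This operation preserves coherence and the degree of the root face. It is at most $C_j$-to-one, and it changes the weight by a factor bounded below in terms of $j$.

For $j=1$, deleting the wired loop leaves a coherent network with a marked corner. By \eqref{eq:euler}, the operator $t\partial_t$ multiplies the weight of a network with $e$ edges by $e+1$. This gives the second and the last bounds. For the third one, reroot at the marked corner of the wired face, and regard the old root as a marked corner in a free face of degree $b$.
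\end{proof}

\begin{lemma}\label{lem:apriori}
At $t=t_c$, for all $B\ge1$, we have $\sum_{b\le B}\partial_t(G_b+w_b)\le CB^{2/3}$.
\end{lemma}

\begin{proof}
Fix $\delta\in(0,1]$. For small $t$, differentiating $K(m(x))=x$ in $t$ gives $a\,\partial_t(G-Q)\,dm=-\partial_tm\,dx$. We extract $\partial_tG(1+\delta)$ by Cauchy's formula and move the contour to the line $\Re x=1$. By \eqref{eq:line},
\[
\partial_tG(1+\delta)=\frac1{2\pi i}\int_{\mathbb R}\frac{\partial_t\eta(\tau)}{\delta-i(\tau+a\eta(\tau))}\,d\tau .
\]
The right side is analytic in $t\in(0,t_c)$. Indeed, $\eta$ is analytic in $|t|<t_c$ and locally uniformly $O(1/(1+|\tau|))$, and the denominator stays away from $0$ for $t$ near the real axis. The left side is a power series in $t$ with non-negative coefficients. By Pringsheim's theorem, it converges and the identity holds for all $t<t_c$. Lemma \ref{lem:eta} now gives
\[
\partial_tG(1+\delta)\le C\int_{\mathbb R}\frac{|\tau|^{-2/3}}{\sqrt{\delta^2+\tau^2}}\,d\tau=C\delta^{-2/3}.
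\]
Cauchy's formula expresses $\partial_tw(1+\delta)$ as the same integral with denominator $\delta-i\tau$, so it obeys the same bound. Let $t\uparrow t_c$ and take $\delta=1/B$.
\end{proof}

Together, the two lemmas give
\begin{equation}\label{eq:start}
\sum_{b\ge1}\beta_b^{(j)}\,b^{s-1}<\infty\qquad\text{for all $s<1/3$ and all $j$.}
\end{equation}

\subsection{The linear equation at criticality}

\begin{proposition}\label{prop:critical}
At $t=t_c$, the identities \eqref{eq:E1} (for every $j$) and \eqref{eq:E2} (for $j=1$) hold for all $\rho\in(0,1)$.
\end{proposition}

\begin{proof}
Fix $x_1>1$, and let $\Psi$ be either of the two test functions. Integrating by parts,
\[
\langle\Psi\rangle=\sum_{b\ge1}\frac{\dot G_b}{b}\,\frac1{2\pi i}\int_{\Re x=1}m^{-b}\,d\Psi .
\]
Networks counted by $\dot G_b$ have at least $b/2$ edges, so $|\dot G_b(t)|\le(|t|/t_c)^{b/2}\beta^{(j)}_b$. By \eqref{eq:start}, this decays exponentially in $b$, locally uniformly in $|t|<t_c$. For real $t$ we have $|m|\ge1$ on the line, and $m$ moves by a uniformly small amount when $t$ moves to a nearby complex value. Since $c_\pm$ are analytic and $c_+<1$, the bracket $\langle\Psi\rangle$ is analytic in $t\in(0,t_c)$. So are $S_j(\rho)$ and, for $j=1$, $\dot w(x_1)$, by Lemmas \ref{lem:surgery} and \ref{lem:apriori}. The identities therefore hold for all $t<t_c$.

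Now let $t\uparrow t_c$. On the line, $|d\Psi/d\tau|\le C|\tau|^{-1/2}(1+|\tau|)^{-3/2}$ uniformly for $t$ near $t_c$. Also $|m|\ge1$ and $\sum_b\beta_b^{(j)}/b<\infty$, so dominated convergence applies. Finally, at $t_c$ the number $1/z(x_1)$ takes every value in $(0,1)$.
\end{proof}

\section{The critical exponent}\label{sec:exponent}

In this section $t=t_c$. Put $\mu=m-1$ and $u=\log z$. For $y\to0$ with $\Im y>0$, \eqref{eq:puiseux} and \eqref{eq:m} give
\[
\mu=a\sqrt3\,(\tfrac23)^{1/3}\,e^{i\pi/6}\,y^{2/3}\big(1+O(|y|^{1/3})\big),
\]
since $1-e^{-2i\pi/3}=\sqrt3\,e^{i\pi/6}$. Hence $\mu$ is a conformal coordinate in a small sector $\pi/8<\arg y<7\pi/8$. As $y\sim\frac{\sqrt3}4u^2$, there is a constant $\kappa>0$ such that, in this sector,
\begin{equation}\label{eq:angle}
u=\kappa\,e^{-i\pi/8}\mu^{3/4}\big(1+O(|\mu|^{1/2})\big).
\end{equation}
The angle $\pi/8$ is responsible for the value of the exponent.

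We deform the line $\Re x=1$ into a contour $\cC$ as follows. For a small $\mu_0>0$, the portion $\mu\in[0,i\mu_0]$ is replaced by the segment from $0$ to $\mu_0e^{i\pi/3}$, followed by the circular arc to $i\mu_0$. The lower half is the mirror image. This does not change the integrals in \eqref{eq:bracket}. On the two segments, $|m|\ge1+|\mu|/2$ and $\arg u$ is close to $\pm\pi/8$. The rest of $\cC$ contributes an exponentially small amount to $\int|m|^{-b-1}|dm|$ as $b\to\infty$.

\subsection{A Dirichlet series}
We use two classical facts about Dirichlet series $\sum a_bb^{-\sigma}$ with $a_b\ge0$. By Landau's theorem, the abscissa of convergence is a singularity. By the Wiener--Ikehara theorem \cite[Chapter III]{Kor}, if the series converges for $\Re\sigma>1$ and extends meromorphically across $\Re\sigma=1$, its only pole on that line being a simple one at $1$ with residue $R$, then $\sum_{b\le B}a_b\sim RB$.

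\begin{proposition}\label{prop:beta}
There is a constant $C>0$ such that $\sum_{b\le B}\beta_b^{(1)}\sim CB^{1-s_*}$ as $B\to\infty$.
\end{proposition}

\begin{proof}
We write $\theta=4s/3$ throughout, and set $M_j(s)=\sum_b\beta_b^{(j)}b^{s-1}$.

\emph{Step 1: a Mellin transform.} For $0<\theta<1$ and $z\notin[0,1]$,
\[
\frac{\sin\pi\theta}\pi\int_0^1\chi_\rho(z)\,\rho^{\theta-1}(1-\rho)^{-\theta}\,d\rho=(1-1/z)^{-\theta}-1 .
\]
We integrate \eqref{eq:E1} against this weight, for $0<s<1/3$. On the two segments, $|\chi_\rho(z)|+|\chi_\rho(1/z)|\le C/(|u|+1-\rho)$, and elsewhere on $\cC$ these functions are bounded. The $b$-th term thus converges absolutely and is $O(\beta^{(j)}_bb^{s-1})$, so Fubini's theorem applies by \eqref{eq:start}. We get
\begin{equation}\label{eq:mellin}
\sum_{b\ge1}\beta_b^{(j)}\Phi_s(b)=\Sigma_j(s):=\sum_{h\ge1}h\,\pi_h\,\frac{\Gamma(h+\theta)}{\Gamma(\theta)\,h!},
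\end{equation}
where
\[
\Phi_s(b)=\frac1{2\pi i}\int_{\cC}\Big(2(1-1/z)^{-\theta}+(1-z)^{-\theta}\Big)m^{-b-1}\,dm .
\]
The function $\Sigma_j$ is a polynomial in $s$. Since $x=1+\frac{\sqrt3}4(z+z^{-1}-2)$, the numbers $\pi_h$ form the law of a lazy simple random walk at time $j$. So for fixed real $s\in(0,1)$, $\Sigma_j(s)$ is of order $j^{2s/3}$ as $j\to\infty$.

\emph{Step 2: the kernel.} The function $\Phi_s(b)$ is analytic in the strip $0<\Re s<1$. By \eqref{eq:angle}, on the upper segment the factor in large parentheses equals
\[
\kappa^{-\theta}\mu^{-s}\big(2e^{i\pi\theta/8}+e^{9i\pi\theta/8}+O(|\mu|^{1/2})\big).
\]
On the lower segment the two phases are reversed. Laplace's method gives, locally uniformly in the strip,
\[
\Phi_s(b)=D(s)\,b^{s-1}+O(b^{\Re s-3/2}),\qquad D(s)=\frac{\Gamma(1-s)}{\pi\kappa^{\theta}}\Big(2\sin\frac{\pi s}6+\sin\frac{3\pi s}2\Big).
\]
With $\xi=2\cos(\pi s/3)$ we have the factorization
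\[
2\sin\frac{\pi s}6+\sin\frac{3\pi s}2=\sin\frac{\pi s}6\;(\xi-1)\,(\xi^3+2\xi^2-\xi-3).
\]
In the strip, $s\mapsto\xi$ is injective, $\xi\ne1$ and $\Re\xi>0$. The two non-real roots of the cubic have real part $-1-\gamma/2<0$. So $D$ has exactly one zero in the strip, a simple one at $s_*$, and $D>0$ on $(0,s_*)$.

\emph{Step 3: convergence up to $s_*$.} Equation \eqref{eq:mellin} now reads
\begin{equation}\label{eq:DM}
D(s)M_j(s)=\Sigma_j(s)-E_j(s),\qquad|E_j(s)|\le C\,M_j(\Re s-\tfrac12).
\end{equation}
Here $C$ is locally uniform in $s$ and does not depend on $j$, and $E_j$ is analytic in the part of the strip where the series on the right converges. Thus \eqref{eq:DM} continues $M_j$ meromorphically, within the strip, by $1/2$ beyond its half-plane of convergence. By \eqref{eq:start} and Landau's theorem, $M_j$ converges for $\Re s<s_*$. It then extends to $\Re s<1$ with at most a simple pole at $s_*$. This pole is present if and only if $\Sigma_j(s_*)\ne E_j(s_*)$.

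\emph{Step 4: the pole is present.} For any $B$ we have $M_j(0)\le B^{-1/2}M_j(\frac12)+\sum_{b\le B}\beta_b^{(j)}$. Insert this in \eqref{eq:DM} at $s=1/2$, with $B$ large and independent of $j$. Using the third bound of Lemma \ref{lem:surgery}, we get
\[
M_j(\tfrac12)\le C\big(j^{1/3}+\partial_tw_j\big).
\]
By Lemma \ref{lem:apriori}, $\partial_tw_j\le1$ for infinitely many $j$. For those $j$ we have $|E_j(s_*)|\le CM_j(\frac12)\le Cj^{1/3}$, whereas $\Sigma_j(s_*)$ is of order $j^{2s_*/3}\gg j^{1/3}$. So $M_j(s)\to\infty$ as $s\uparrow s_*$ for some $j$. By the first bound of Lemma \ref{lem:surgery}, the same is true of $M_1$.

The Wiener--Ikehara theorem, applied with $a_b=\beta_b^{(1)}b^{s_*}$, gives $\sum_{b\le B}\beta_b^{(1)}b^{s_*}\sim CB$ with $C>0$. Summation by parts completes the proof.
\end{proof}

\subsection{Volume of the cluster}
From now on $j=1$, and $\theta=4s_*/3=1.2216\ldots$ lies in $(1,2)$.

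\begin{lemma}\label{lem:wdot}
The function $\dot w$ extends analytically to $\mathbb C\setminus[1-\sqrt3,1]$. There is a constant $C>0$ such that $\dot w(1+y)\sim Cy^{\theta/2-1}$ as $y\to0$ with $|\arg y|<\pi$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:beta} and summation by parts, $\dot G(1+\mu)\sim C\mu^{s_*-1}$ as $\mu\to0$ with $|\arg\mu|\le\pi/3$. So the form $\omega=\dot G(m)\,dm$ is integrable on $\cC$, and $\langle\Psi\rangle=\frac1{2\pi i}\int_\cC\Psi\,\omega$. Writing $z(x_1)=e^v$, equation \eqref{eq:E2} becomes
\begin{equation}\label{eq:I}
\sqrt{(x_1-1)(x_1-1+\sqrt3)}\;\dot w(x_1)=S_1(e^{-v})-I(v),\qquad I(v)=\frac1{2\pi i}\int_\cC\frac{\omega}{e^{u+v}-1}.
\end{equation}
The right side is an analytic function of $e^v$ for $\Re v>0$. This provides the continuation.

Since $\theta>1$, the form $\omega/u$ is integrable near $u=0$, and we may let $\rho\uparrow1$ in \eqref{eq:E1}. The test function tends to $\frac1{z-1}-1$, so $I(0)=S_1(1)$. The right side of \eqref{eq:I} is therefore $I(0)-I(v)+O(|v|)$. Moreover, for small $u$ and $v$,
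\[
\frac1{e^u-1}-\frac1{e^{u+v}-1}=\frac{v}{u(u+v)}+O(|v|).
\]
By \eqref{eq:angle}, on the two segments $\omega=(C+o(1))\,e^{\pm i\pi\theta/8}u^{\theta-1}du$. There we also have $|u|+|v|\le C|u+v|$ whenever $\Re v>0$. We rescale $u$ by $|v|$, apply dominated convergence, and use the formula $\int_0^\infty\frac{v\,u^{\theta-2}}{u+v}\,du=\frac{\pi v^{\theta-1}}{\sin\pi(\theta-1)}$. This gives
\[
I(0)-I(v)\sim C\,\frac{\sin(\pi\theta/8)}{\sin\pi(\theta-1)}\,v^{\theta-1}\qquad(v\to0,\ \Re v>0).
\]
The constant is positive, and $x_1-1\sim\frac{\sqrt3}4v^2$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\widehat w_\ell$ and $\widehat w^\bullet_\ell$ be the contributions to $w_\ell$ and $\dot w_\ell$ of the maps of the $\ell$-gon. We include the one-edge tree in $\widehat w_2$. Let $\ell\ge3$. A network counted by $\widehat w_\ell^\bullet$ is obtained by inserting a wired loop in an inner corner at a vertex of the cluster, and this divides the weight of the host face by $2$. Hence
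\begin{equation}\label{eq:ratio}
\mathbb E[\vol(\fS_\ell)]=\ell+2\,\widehat w_\ell^\bullet/\widehat w_\ell .
\end{equation}

Now split a network with a wired root face at the pinch points of its boundary. It consists of the piece containing the root edge, or the marked face, with an arbitrary wired network attached in each boundary corner of that piece. The attached networks do not affect which vertices of the piece are in the cluster. Therefore
\[
xw(x)=t+\sum_{\ell\ge1}\widehat w_\ell\Big(\frac{w(x)}t\Big)^\ell,\qquad\sum_{n\ge1}\frac{\dot w_n}n\,x^{-n}=\sum_{\ell\ge1}\frac{\widehat w^\bullet_\ell}\ell\Big(\frac{w(x)}t\Big)^\ell .
\]
We take $w$ as the variable. By \eqref{eq:cubic} with $\zeta=0$, the inverse of $w(x)$ near $x=\infty$ is
\[
X(w)=1+\frac{(\frac13-w)^{3/2}\big(3(\frac13-w)^{1/2}+(3-w)^{1/2}\big)}{4w},
\]
and the two identities become
\begin{equation}\label{eq:simple}
t+\sum_\ell\widehat w_\ell\,(6w)^\ell=wX(w),\qquad\sum_\ell\widehat w^\bullet_\ell\,(6w)^\ell=-w\,X'(w)\,\dot w(X(w)).
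\end{equation}
The first one gives $2^\ell\,\widehat w_\ell\sim C\ell^{-5/2}$.

For the second one, we check that $X(w)\notin[1-\sqrt3,1]$ when $0<|w|\le1/3$ and $w\ne1/3$. By symmetry there are three cases.
\begin{itemize}
\item If $w\in(0,\frac13)$, then $X(w)>1$.
\item On $[-\frac13,0)$ the function $X$ is decreasing, so $X(w)\le X(-\frac13)=-\sqrt5/3<1-\sqrt3$.
\item If $\Im w>0$, put $\phi=-\arg(\frac13-w)>0$. The triangle with vertices $0,\frac13,w$ shows that $2\phi+\arg w\le\pi$. Since $-2\phi-\arg w<\arg(X(w)-1)<0$, the number $X(w)$ is not real.
\end{itemize}
Near $w=\frac13$ we have $X(w)-1\sim C(\frac13-w)^{3/2}$, so a sector $|\arg(\frac13-w)|<0.6\,\pi$ is mapped into $|\arg y|<\pi$. By Lemma \ref{lem:wdot}, the second series in \eqref{eq:simple} is thus analytic in a $\Delta$-domain at $\frac13$, where it is equivalent to
\[
C\,(\tfrac13-w)^{\frac12+\frac32(\frac\theta2-1)}=C\,(\tfrac13-w)^{s_*-1}.
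\]
The transfer theorem \cite[Corollary VI.1]{FS} gives $2^\ell\,\widehat w^\bullet_\ell\sim C\ell^{-s_*}$. As $5/2-s_*>1$, the theorem follows from \eqref{eq:ratio}.
\end{proof}

\subsection{A prediction for Euclidean lattices}\label{sec:kpz}
This last subsection is heuristic. A Boltzmann map of the $\ell$-gon has about $\ell^2$ edges, so Theorem \ref{thm:main} assigns to the cluster the quantum dimension $1-\Delta$, with $\Delta=(2s_*-1)/4$. The KPZ relation \cite{KPZ} converts $\Delta$ into a Euclidean dimension $d$ through $1-\frac d2=\frac23\Delta^2+\frac13\Delta$. As a check, replacing $s_*$ by $3/4$ gives the exponent $7/4$ and the dimension $91/48$ of percolation clusters.

\begin{conj}
Orient the edges of $\mathbb Z^2$ independently and uniformly. The probability that the strongly connected cluster of the origin has diameter at least $n$ is $n^{d-2+o(1)}$, where
\[
d=\frac{25}{12}-\frac3{\pi^2}\Big(\arccos\frac\gamma2\Big)^2=1.8035\ldots
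\]
\end{conj}

This value is consistent with the simulations of \cite{dN}.

\begin{thebibliography}{99}

\bibitem{BDS} N.~Berestycki and W.~Da Silva. The self-dual point of Fortuin--Kasteleyn planar maps is critical. arXiv:2512.05867.

\bibitem{BCM} O.~Bernardi, N.~Curien and G.~Miermont. A Boltzmann approach to percolation on random triangulations. \emph{Canad. J. Math.} 71 (2019). arXiv:1705.04064.

\bibitem{BT} F.~Boesch and R.~Tindell. Robbins's theorem for mixed multigraphs. \emph{Amer. Math. Monthly} 87 (1980). (A two-way edge of a strongly connected mixed graph can be oriented without destroying strong connectivity, unless it is a bridge.)

\bibitem{BBG} G.~Borot, J.~Bouttier and E.~Guitter. Loop models on random maps via nested loops: case of domain symmetry breaking and application to the Potts model. \emph{J. Phys. A} 45 (2012), 494017.

\bibitem{BH} S.~R.~Broadbent and J.~M.~Hammersley. Percolation processes I. Crystals and mazes. \emph{Proc. Cambridge Philos. Soc.} 53 (1957).

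\bibitem{Cai} G.~Cai. Monochromatic arm exponents for critical planar percolation. arXiv:2611.05101.

\bibitem{Daul} J.-M.~Daul. $Q$-states Potts model on a random planar lattice. arXiv:hep-th/9502014.

\bibitem{dN} A.~W.~T.~de Noronha, A.~A.~Moreira, A.~P.~Vieira, H.~J.~Herrmann, J.~S.~Andrade and H.~A.~Carmona.Percolation on an isotropically directed lattice. \emph{Phys. Rev. E} 98 (2018), 062116.

\bibitem{FS} P.~Flajolet and R.~Sedgewick. \emph{Analytic Combinatorics}. Cambridge University Press, 2009.

\bibitem{Gri} G.~Grimmett. Infinite paths in randomly oriented lattices. \emph{Random Structures Algorithms} 18 (2001).

\bibitem{KPZ} V.~G.~Knizhnik, A.~M.~Polyakov and A.~B.~Zamolodchikov. Fractal structure of 2D quantum gravity. \emph{Modern Phys. Lett. A} 3 (1988).

\bibitem{Kor} J.~Korevaar. \emph{Tauberian Theory: A Century of Developments}. Springer, 2004.

\bibitem{LV} M.~Las Vergnas. Acyclic and totally cyclic orientations of combinatorial geometries. \emph{Discrete Math.} 20 (1977).

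\bibitem{McD} C.~McDiarmid. General percolation and random graphs. \emph{Adv. in Appl. Probab.} 13 (1981).

\bibitem{Men} L.~M\'enard. Percolation probability and critical exponents for site percolation on the UIPT. arXiv:2201.11920.

\bibitem{MN} L.~M\'enard and P.~Nolin. Percolation on uniform infinite planar maps. \emph{Electron. J. Probab.} 19 (2014).

\bibitem{NQSZ} P.~Nolin, W.~Qian, X.~Sun and Z.~Zhuang. Backbone exponent for two-dimensional percolation. arXiv:2309.05050.

\bibitem{Red} S.~Redner. Directed and diode percolation. \emph{Phys. Rev. B} 25 (1982).

\bibitem{ZJ} P.~Zinn-Justin. The dilute Potts model on random surfaces. \emph{J. Statist. Phys.} 98 (2000).

\end{thebibliography}

\end{document}
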